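\documentclass[oneside,a4paper]{amsart}
\usepackage{amsthm,amsmath,amssymb,mathrsfs,enumerate}

\newcommand{\Bai}{{}^\omega\omega}
\newcommand{\Can}{{}^\omega 2}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\E}{\mathcal{E}}
\newcommand{\Pa}{\mathcal{P}}
\newcommand{\W}{\mathsf{W}}
\newcommand{\D}{\mathsf{D}}
\newcommand{\Bor}{\mathsf{Bor}}
\newcommand{\bSigma}{\mathbf{\Sigma}}
\newcommand{\bPi}{\mathbf{\Pi}}
\newcommand{\bDelta}{\mathbf{\Delta}}
\newcommand{\conc}{{}^\smallfrown}
\newcommand{\leng}{{\rm lh}}
\newcommand{\code}{{\rm code}}
\newcommand{\tp}[1]{\langle #1\rangle}

\newtheorem*{main}{Main Theorem}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{question}{Question}
\newtheorem{claim}{Claim}[theorem]
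\newtheorem{defin}{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\begin{document}

\title[Complete $\bSigma^1_2$ reducibilities]{Complete $\bSigma^1_2$ reducibilities for relations, functions and sets}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that every $\bSigma^1_2$ quasi-order is Borel reducible to Borel reducibility between countable Borel equivalence relations. The same holds for $\bDelta^0_\xi$-reducibility between Borel equivalence relations, for continuous reducibility between Baire class $2$ functions, and for Wadge reducibility between $G_\delta$ subsets of $\RR^4$. The method also shows that homeomorphism of Polish spaces is a complete $\bSigma^1_2$ equivalence relation.
\end{abstract}

\maketitle

\section{Introduction}

To compare two objects by a reducibility, one fixes a collection $\F$ of admissible maps and asks whether some member of $\F$ pulls the second object back to the first. For Borel subsets of the Baire space $\Bai$, the shape of the resulting hierarchy hardly depends on $\F$. It is well-founded, with antichains of size at most two, when $\F$ consists of the continuous functions (Wadge, Martin and Monk; see \cite{wadge}) or of the Borel functions (Andretta and Martin \cite{AM}). Motto Ros \cite{MR} proved the same for every Borel-amenable $\F$, and in particular for the set $\D_\xi$ of all $\bDelta^0_\xi$-functions.

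Subsets of $\Bai$, however, are only the simplest objects that these maps are used to compare. The question which guides \cite{MR} therefore has the following continuation.

\begin{question}\label{qmain}
Which structures of degrees do these reductions induce on equivalence relations, on functions, and on subsets of spaces of positive dimension?
\end{question}

On Borel objects all these reducibilities are $\bSigma^1_2$ quasi-orders. We will show that in each of the three directions nothing more can be said. Call a $\bSigma^1_2$ quasi-order \emph{complete} if every $\bSigma^1_2$ quasi-order is Borel reducible to it, and similarly for equivalence relations (see Definition \ref{defcomplete}).

\begin{main}
Each of the following is a complete $\bSigma^1_2$ quasi-order:
\begin{enumerate}[i)]
\item Borel reducibility between countable Borel equivalence relations;
\item $\D_\xi$-reducibility between Borel equivalence relations on $\Bai$, for each $1\leq\xi<\omega_1$;
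\item continuous reducibility between Baire class $2$ functions from $\Bai$ to $\Bai$;
\item Wadge reducibility between $G_\delta$ subsets of $\RR^n$ for $n\geq4$, and $\D_2$-reducibility between $G_\delta$ subsets of $\RR^n$ for $n\geq 3$.
\end{enumerate}
Moreover, Borel bireducibility and Borel isomorphism of countable Borel equivalence relations, and homeomorphism of Polish spaces, are complete $\bSigma^1_2$ equivalence relations.
\end{main}

The closest earlier results are the following. Adams and Kechris \cite{AK} embedded the inclusion order on Borel sets into the quasi-order in \textit{i)}, and proved that this quasi-order is $\bSigma^1_2$-complete \emph{as a set of pairs}. Gao \cite{gao} showed that every analytic equivalence relation is Borel reducible to bireducibility. Completeness as a quasi-order asks for more than completeness as a set, because the two objects to be compared must be built independently of each other. As far as we know, it had remained open.

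For functions, continuous reducibility is a well-quasi-order on Borel functions with finite range by van Engelen, Miller and Steel \cite{EMS}. Carroy and Pequignot \cite{CP} proved that it is a well-quasi-order on continuous functions with zero-dimensional analytic domain, and proposed to study wider classes of definable functions. (The finer relation of topological embeddability is above all analytic quasi-orders already on continuous functions \cite{CPV}.)

For sets, large antichains in positive dimension were found in \cite{schlicht,IST,MSS}. On the other hand, $\D_\xi$-reducibility on $\RR^n$ is Wadge-like for $\xi\geq3$ by \cite{MSS}, so part \textit{iv)} covers exactly the remaining levels when $n\geq4$. Finally, homeomorphism of Polish spaces was known to be above every analytic equivalence relation \cite{FLR}, while for compact metric spaces it is a complete orbit equivalence relation \cite{zielinski}.

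All our proofs rest on one device, described in Section \ref{secprel}. Given a $\bSigma^1_2$ quasi-order $R$, we attach to each point $x$ the space of all finite \emph{paths} of purported witnesses which end at $x$. A true witness for $x\mathrel{R}y$ yields a reduction, because it can be appended to every path. Conversely, any reduction must send the trivial path at $x$ to some path ending at $y$, and we arrange that the witnesses along this path are then forced to be true. Closing witnesses under composition is also the idea behind the normal form of Louveau and Rosendal \cite{LR} for analytic quasi-orders. The new difficulty is that being a true witness is a coanalytic condition, which has to be tested by Borel objects. We do this for equivalence relations in Section \ref{secrel}, for functions in Section \ref{secfun}, for sets in Section \ref{secsets}, and for Polish spaces in Section \ref{sechomeo}.

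\section{Preliminaries}\label{secprel}

Our base theory is $\mathsf{ZFC}$. For undefined notions we refer to \cite{kechris}.

\subsection{Notation}

A function between Polish spaces is in $\D_\xi$ if the preimage of every $\bSigma^0_\xi$ set is $\bSigma^0_\xi$. Thus $\D_1$ is the set $\W$ of continuous functions. The set of Borel functions is denoted by $\Bor$. The length of a sequence $s$ is $\leng(s)$, and $s^-$ is obtained from a nonempty finite $s$ by deleting its last term. The countable set of eventually zero elements of $\Can$ is denoted by $Q$.

Let $C\subseteq\Can\times\Bai$ have nonempty closed sections $C_x$, and suppose that $\{x\mid C_x\cap U\neq\emptyset\}$ is Borel for each open $U$. Then the usual continuous retractions $r_x\colon\Bai\to C_x$ (\cite[2.8]{kechris}) depend on $x$ in a Borel way. We will call them the \emph{canonical retractions}.

\subsection{Reducibilities}

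Let $\F$ be a set of functions. For sets we write $A\leq_\F B$ if $A=\theta^{-1}(B)$ for some $\theta\in\F$. For equivalence relations we write $E\leq_\F E'$ if some $\theta\in\F$ satisfies $u\mathrel{E}v\iff\theta(u)\mathrel{E'}\theta(v)$. For functions we write $f\leq g$, and say that $f$ \emph{continuously reduces} to $g$, if $f=\tau\circ g\circ\sigma$ for some continuous $\sigma$ and some continuous $\tau$ defined on the range of $g\circ\sigma$.

A family $\tp{O_x\mid x\in\Can}$ of sets, relations or functions is \emph{Borel} if the set $\{(x,u)\mid u\in O_x\}$ is Borel, functions being identified with their graphs.

\begin{defin}\label{defcomplete}
A reducibility $\preceq$ on a class $\mathcal K$ of objects is a \emph{complete $\bSigma^1_2$ quasi-order} if the relations
\[ \{(x,y)\mid O_x\preceq O_y\}, \]
for $\tp{O_x\mid x\in\Can}$ a Borel family in $\mathcal K$, are exactly the $\bSigma^1_2$ quasi-orders on $\Can$. \emph{Complete $\bSigma^1_2$ equivalence relations} are defined in the same way.
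\end{defin}

A Borel family yields a Borel map into any of the usual spaces of codes. Also, a quasi-order on a standard Borel space can be moved into $\Can$ and extended by equality. So the definition does give the universality property stated in the Introduction.

In all our cases, the relation induced on a Borel family is $\bSigma^1_2$. Indeed, being a code for a Borel reduction, or for a Borel isomorphism, is a $\bPi^1_1$ condition. So is being a code for a function in $\D_\xi$, because by Louveau's theorem \cite{louveau} the codes of those Borel sets which are $\bSigma^0_\xi$ form a $\bPi^1_1$ set. Finally, $f\leq g$ holds just in case there is a continuous $\sigma$ such that $g\sigma(u_k)\to g\sigma(u)$ always implies $f(u_k)\to f(u)$. Hence we will only have to realize each $\bSigma^1_2$ quasi-order.

\subsection{Paths}

\emph{For the rest of the paper fix a $\bSigma^1_2$ quasi-order $R$ on $\Can$}. Let $\E=(\Can)^3$, and call $a=(v,w,\beta)\in\E$ an \emph{edge from $v$ to $w$}. There is a $\bPi^1_1$ set of edges, which we call \emph{valid}, such that $v\mathrel{R}w$ if and only if there is a valid edge from $v$ to $w$.

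A \emph{path} of length $n\geq0$ is a tuple $p=(v_0,a_1,\dots,a_n)$, where $a_i$ is an edge from $v_{i-1}$ to $v_i$ for some $v_1,\dots,v_n$. Its \emph{origin} is $v_0$ and its \emph{end} is $v_n$. If all its edges are valid then $v_0\mathrel{R}v_n$. The paths of length $n$ form a compact space $\Pa_n$, and $\Pa$ is the topological sum of these spaces. We write $\Pa^x$ and $\Pa^x_n$ for the closed subsets consisting of the paths which end at $x$, and $\tp{x}$ for the path of length $0$ at $x$.

The invalid edges form an analytic set, which is the projection of a closed subset of $\E\times(\Can\setminus Q)$. Let $K$ be the closure of this subset in $\E\times\Can$. Then $K$ is compact, and, as in Hurewicz's classical argument,
\[ a\text{ is valid}\iff K_a\subseteq Q. \]
Put $Z=2\times\Can$. To a path $p=(v,a_1,\dots,a_n)$ we associate the subset
\[ F(p)=\{(0,v)\}\cup\bigl(\{1\}\times(Q\cup K_{a_1}\cup\dots\cup K_{a_n})\bigr) \]
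of $Z$. Note that $\{(p,z)\mid z\in F(p)\}$ is $K_\sigma$.

\begin{lemma}\label{lempath}
\begin{enumerate}[a)]
\item If $a$ is a valid edge from $x$ to $y$, then $p\mapsto p\conc a$ is a continuous injection of $\Pa^x$ into $\Pa^y$ which preserves origins and satisfies $F(p\conc a)=F(p)$.
\item If $p\in\Pa^y$ and $F(p)\subseteq F(\tp{x})$, then $x\mathrel{R}y$.
\end{enumerate}
\end{lemma}

\begin{proof}
Part \textit{a)} holds because $K_a\subseteq Q$. In part \textit{b)}, the inclusion says that the origin of $p$ is $x$ and that all edges of $p$ are valid.
\end{proof}

\section{Equivalence relations}\label{secrel}

We will use the following consequence of superrigidity.

\begin{theorem}[Adams and Kechris {\cite[Section 4]{AK}}]\label{thAK}
There are a Borel family $\tp{G_z\mid z\in\Can}$ of countable Borel equivalence relations on $\Can$ and a Borel assignment $z\mapsto\mu_z$ of nonatomic, $G_z$-invariant, $G_z$-ergodic probability measures such that, for $z\neq z'$, no restriction of $G_z$ to a $\mu_z$-conull Borel set is Borel reducible to $G_{z'}$.
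\end{theorem}

Given a standard Borel space $B$ and a Borel map $\rho\colon B\to\Can$, let $E(B,\rho)$ be the countable Borel equivalence relation on $B\times\Can$ which relates $(b,u)$ to $(b',u')$ when $b=b'$ and $u\mathrel{G_{\rho(b)}}u'$.

\begin{lemma}\label{lemerg}
Let $\theta$ be a Borel reduction to $E(B,\rho)$ of the restriction of $G_z$ to a $\mu_z$-conull invariant Borel set. Then there is a unique $b\in B$ such that $\theta(u)\in\{b\}\times\Can$ for $\mu_z$-almost every $u$, and $\rho(b)=z$.
\end{lemma}

\begin{proof}
The first coordinate of $\theta$ is $G_z$-invariant, so it takes a constant value $b$ on a conull set. On that set the second coordinate reduces $G_z$ to $G_{\rho(b)}$, whence $\rho(b)=z$.
\end{proof}

A Borel reduction may treat different ergodic components independently. It may therefore choose a different path for each $z$, and the sets $F(p)$ cannot be used to test it. We will instead test each path against a single $z$ which is stronger than the reduction itself. The $\bSigma^1_2$-completeness proof in \cite{AK} also passes through Borel uniformizations.

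Fix a continuous map $a\mapsto L_a$ from edges to linear orders on $\omega$ such that $L_a$ is a well-order if and only if $a$ is valid. For $z\in\Can$, a \emph{$z$-hierarchy} on a linear order $L$ is a sequence $H=\tp{H^n\mid n\in\omega}$ of subsets of $\omega$ such that each $H^n$ is the Turing jump of
\[ z\oplus\{(m,k)\mid m<_Ln\text{ and }k\in H^m\}. \]
This is a Borel condition on $(L,z,H)$.

\begin{lemma}\label{lemhier}
If $L$ is a well-order, then for each $z$ there is a unique $z$-hierarchy $H(L,z)$ on $L$, and it is a Borel function of $z$. If $L$ is not a well-order, then no $z$-hierarchy on $L$ is $\Delta^1_1(z)$.
\end{lemma}

\begin{proof}
Existence and uniqueness follow by transfinite recursion, and the function has a Borel graph. Now let $H$ be a $z$-hierarchy on $L$, and let $n_0>_Ln_1>_L\dotsb$. Each $H^{n_k}$ computes both $z$ and the jump of $H^{n_{k+1}}$. By the theorem of Enderton and Putnam \cite{EP}, relativized to $z$, every term of such a sequence computes every $\Delta^1_1(z)$ real. If $H$ were $\Delta^1_1(z)$, it would thus compute its own jump.
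\end{proof}

\begin{theorem}\label{thcber}
There is a Borel family $\tp{E_x\mid x\in\Can}$ of countable Borel equivalence relations on $\Bai$ for which the following are equivalent:
\begin{enumerate}[i)]
\item $x\mathrel{R}y$;
\item $E_x$ is Borel isomorphic to the restriction of $E_y$ to an invariant Borel set;
\item $E_x\leq_\Bor E_y$.
\end{enumerate}
\end{theorem}

\begin{proof}
Let $B_x$ be the Borel set of all tuples $b=(z,p,H_1,\dots,H_n)$ such that $z\in\Can$, $p=(v,a_1,\dots,a_n)\in\Pa^x$, and each $H_i$ is a $z$-hierarchy on $L_{a_i}$. Put
\[ \rho(b)=z\oplus v\qquad\text{and}\qquad E_x=E(B_x,\rho). \]
Every $B_x$ contains the points $b_z=(z,\tp{x})$. Hence the Schr\"oder--Bernstein construction gives a Borel bijection between $\{(x,b,u)\mid b\in B_x,\ u\in\Can\}$ and $\Can\times\Bai$ which preserves the first coordinate. We may therefore regard the $E_x$ as a Borel family of relations on $\Bai$.

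Assume \textit{i)}, and let $a$ be a valid edge from $x$ to $y$. The map
\[ (z,p,H_1,\dots,H_n)\mapsto(z,p\conc a,H_1,\dots,H_n,H(L_a,z)) \]
is a Borel injection of $B_x$ into $B_y$ which preserves $\rho$. Its product with the identity of $\Can$ witnesses \textit{ii)}. Clearly \textit{ii)} implies \textit{iii)}.

Let now $\theta$ be a Borel reduction of $E_x$ to $E_y$. By Lemma \ref{lemerg}, for each $z$ there is a unique $\varphi(z)\in B_y$ such that
\[ \theta(b_z,u)\in\{\varphi(z)\}\times\Can\quad\text{for $\mu_{z\oplus x}$-almost every }u, \]
and $\rho(\varphi(z))=z\oplus x$. The graph of $\varphi$ is Borel by \cite[17.25]{kechris}, so $\varphi$ is a Borel function. Choose $z$ computing a Borel code for it. Then $\varphi(z)$ is $\Delta^1_1(z)$, and it has the form $(z,p,H_1,\dots,H_n)$ with $p$ a path from $x$ to $y$. Each $H_i$ is a $z$-hierarchy which is $\Delta^1_1(z)$. By Lemma \ref{lemhier} all edges of $p$ are valid, and so $x\mathrel{R}y$.
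\end{proof}

\begin{corollary}
Borel bireducibility and Borel isomorphism of countable Borel equivalence relations are complete $\bSigma^1_2$ equivalence relations.
\end{corollary}

\begin{proof}
Suppose that $R$ is an equivalence relation. If $x\mathrel{R}y$, then part \textit{ii)} of Theorem \ref{thcber} holds in both directions, so $E_x$ and $E_y$ are Borel isomorphic by Schr\"oder--Bernstein. Otherwise $E_x\nleq_\Bor E_y$.
\end{proof}

The reductions just used have unbounded Borel rank. At a fixed level we need a different way of tying the ergodic components together.

\begin{lemma}\label{lempi}
Let $1\leq\xi<\omega_1$. There is a Borel map $\pi\colon\Bai\to\Can$ with a Borel right inverse such that every $\D_\xi$-function from $\Bai$ to a zero-dimensional Polish space which is constant on each fibre of $\pi$ is constant.
\end{lemma}

\begin{proof}
Identify $\Bai$ with ${}^\omega(\Bai)$, take a $\bSigma^0_{\xi+1}$-complete set $U\subseteq\Bai$, and put $\pi(\tp{u_n\mid n\in\omega})=\tp{\chi_U(u_n)\mid n\in\omega}$. A point of $U$ and a point of its complement give a right inverse.

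Fix $A\in\bDelta^0_{\xi+1}\setminus\bDelta^0_\xi$. The sets $\emptyset$, $\Bai$, $A$ and $\Bai\setminus A$ are all Wadge reducible to $U$. So for any $w\neq w'$ there is a continuous $h$ such that $\pi\circ h$ equals $w$ on $A$ and $w'$ off $A$. It follows that no $\bDelta^0_\xi$ set contains one fibre of $\pi$ and misses another. Now apply this to the preimages of clopen sets.
\end{proof}

\begin{theorem}\label{thlevels}
Let $1\leq\xi<\omega_1$. There is a Borel family $\tp{E_x\mid x\in\Can}$ of Borel equivalence relations on $\Bai$ such that
\[ x\mathrel{R}y\iff E_x\leq_\F E_y\qquad\text{whenever }\W\subseteq\F\subseteq\D_\xi. \]
\end{theorem}

\begin{proof}
Index the relations of Theorem \ref{thAK} by $Z$, and regard the map of Lemma \ref{lempi} as a map $\pi\colon\Bai\to Z\times\Can$. Define $E_x$ on $\Pa^x\times\Bai$ as follows. If $\pi(t)=(z,u)$ and $\pi(t')=(z',u')$, then $(p,t)\mathrel{E_x}(p',t')$ just in case $p=p'$ and
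\[ \text{either }z,z'\in F(p),\quad\text{or }z=z'\notin F(p)\text{ and }u\mathrel{G_z}u'. \]
The domain of $E_x$ is closed in $\Pa\times\Bai$, which is homeomorphic to $\Bai$. Pulling $E_x$ back by the canonical retraction gives a relation on $\Bai$ which is continuously bireducible with it, so it is enough to consider $E_x$ itself.

If $a$ is a valid edge from $x$ to $y$, then $(p,t)\mapsto(p\conc a,t)$ is a continuous reduction by Lemma \ref{lempath}.

Conversely, let $\theta\in\D_\xi$ reduce $E_x$ to $E_y$. The first coordinate of $\theta(\tp{x},t)$ depends only on $\pi(t)$, so by Lemma \ref{lempi} it is a constant $p\in\Pa^y$. Let $z\notin F(\tp{x})$. Using the right inverse of $\pi$, we obtain a Borel reduction of $G_z$ to the disjoint union of $E(Z\setminus F(p),{\rm id})$ and a single class. The preimage of that class is countable, hence null, so Lemma \ref{lemerg} gives $z\notin F(p)$. Therefore $F(p)\subseteq F(\tp{x})$, and $x\mathrel{R}y$ by Lemma \ref{lempath}.
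\end{proof}

\section{Functions}\label{secfun}

In a Wadge game the reducing player is free to skip ahead. In this Section we build functions for which the continuity of $\tau$ forbids this.

For a countable set $A$, give ${}^{\leq\omega}A$ the topology generated by the sets $\{u\mid s\subseteq u\}$, for $s$ finite, and by their complements. This space is compact, metrizable and zero-dimensional. A sequence converges to an infinite $u$ when it eventually extends each finite initial segment of $u$. It converges to a finite $s$ when it eventually extends $s$ and, for each letter $\ell$, eventually does not extend $s\conc\ell$.

Let $S=\omega\times2$. The second coordinates of the terms of $s\in{}^{\leq\omega}S$ are its \emph{bits}. The bits in positions $0,2,4,\dotsc$ form a sequence $z(s)$, and the remaining ones form a sequence $c(s)$. Let $C$ be the discrete space $\{0,1,2,3\}\sqcup{}^{<\omega}2$, whose elements we call \emph{colours}. If $s$ is finite and nonempty, with last bit $i$, put
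\[ C(s)=\begin{cases}
\{0,\dots,i+2\}&\text{if }\leng(s)=1,\\
\{0,\dots,i\}&\text{if $\leng(s)$ is odd and greater than }1,\\
\{c(s)\}&\text{if $\leng(s)$ is even.}
\end{cases} \]

Let $A=S\sqcup\omega\sqcup(C\times\omega)\sqcup\{*\}$, and let $P\subseteq\Can\times\Can$ be closed and nonempty. We define a compact set $D_P\subseteq{}^{\leq\omega}A$ and a function $g_P\colon D_P\to{}^{\leq\omega}A\sqcup C$. The set $D_P$ has three kinds of points.
\begin{enumerate}[(1)]
\item The \emph{core} consists of those $s\in{}^{\leq\omega}S$ such that $(c(s),z(s))$ extends to a point of $P$. Its finite elements are \emph{nodes} and its infinite elements are \emph{branches}. On the core, $g_P$ is the identity.
\item The \emph{markers} of a nonempty node $s$ are the points $s\conc k$, for $k\in\omega$. We put $g_P(s\conc k)=s^-\conc{*}$.
\item The \emph{tests} of the marker $s\conc k$ are the points $s\conc k\conc(w,l)$, for $w\in C(s)$ and $l\in\omega$. We put $g_P(s\conc k\conc(w,l))=w$.
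\end{enumerate}
Each of the three parts is locally closed, and $g_P$ is continuous on each. A \emph{child} of a node $r$ is a node $s$ with $s^-=r$.

For $Y\subseteq P$, let $g_{P,Y}$ be obtained from $g_P$ by removing from its domain the branches $s$ such that $(c(s),z(s))\notin Y$. We write $\bigoplus$ for the disjoint sum of functions, taken on both domains and codomains, and we order $\Can$ pointwise.

\begin{lemma}\label{lemrigid}
Suppose that $g_{P,Y}\leq\bigoplus_ng_{P_n,Y_n}$. Then there are $n$ and a map $(c,z)\mapsto(c',z')$ from $Y$ to $Y_n$ such that $z\leq z'$. If $P$ projects onto the first factor, the map can be chosen so that $c'$ depends only on $c$.
\end{lemma}

\begin{proof}
Write $f=g_{P,Y}$ and $g=\bigoplus_ng_{P_n,Y_n}$, and let $f=\tau\circ g\circ\sigma$. Tests are isolated. All other points are limits of tests, and hence are points of discontinuity. So $\sigma$ sends non-isolated points to non-isolated points. The core of $f$ has no relatively isolated point, and $\sigma$ is injective on it because $f$ is. Since a marker is isolated among the non-isolated points, $\sigma$ maps the core into the core. In particular $\tau\sigma(u)=u$ for $u$ in the core.

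\begin{claim}\label{claimone}
Let $u$ be in the core, and let $u_k\to u$ be markers which all have the same value. Then $\sigma(u)$ is a node, and for all large $k$ the point $\sigma(u_k)$ is a marker of $\sigma(u)$ or of one of its children.
\end{claim}

\begin{proof}[Proof of the Claim]
The common value of the $u_k$ is different from $u$. Since $\tau$ is continuous, no subsequence of $g\sigma(u_k)$ converges to $\sigma(u)$. But $\sigma(u_k)\to\sigma(u)$, so for large $k$ the point $\sigma(u_k)$ is outside the core. It is thus a marker of some node $s_k$, and its value is $s_k^-\conc{*}$.

If $\sigma(u)$ were a branch, these values would converge to it. So $\sigma(u)$ is a node, say of length $m$, and $s_k$ extends it for large $k$. Whenever $\leng(s_k)\geq m+2$, the point $\sigma(u_k)$ and its value have the same first $m+1$ letters. If this happened infinitely often, a subsequence of the values would again converge to $\sigma(u)$.
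\renewcommand{\qedsymbol}{$\square$ \textit{Claim}}
\end{proof}

\begin{claim}\label{claimtwo}
Let $r$ be a node, and let $i$ be such that the sequences $s_t=r\conc(t,i)$, for $t\in\omega$, are nodes. Then $\sigma(r)$ is a node, and for all large $t$ the point $\sigma(s_t)$ is a child of $\sigma(r)$ and $C(s_t)\subseteq\tau[C(\sigma(s_t))]$.
\end{claim}

\begin{proof}[Proof of the Claim]
Apply Claim \ref{claimone} to $s_t$ and its markers. We get a marker $u_t$ of $s_t$ such that $\sigma(u_t)$ is a marker of a node $s'_t\supseteq\sigma(s_t)$.

The points $u_t$ converge to $r$, and all of them have the value $r\conc{*}$. By Claim \ref{claimone} again, $\sigma(r)$ is a node, and for large $t$ the node $s'_t$ is $\sigma(r)$ or one of its children. On the other hand $\sigma(s_t)\to\sigma(r)$ and $\sigma(s_t)\neq\sigma(r)$, so $\sigma(s_t)$ properly extends $\sigma(r)$ for large $t$. Hence $s'_t=\sigma(s_t)$, and this is a child of $\sigma(r)$.

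Now let $w\in C(s_t)$. For large $l$, the point $\sigma(u_t\conc(w,l))$ is either $\sigma(u_t)$ or one of its tests. The first case is impossible because $w\neq f(u_t)$. So $w=\tau(w')$ for some $w'\in C(\sigma(s_t))$.
\renewcommand{\qedsymbol}{$\square$ \textit{Claim}}
\end{proof}

For each string $b$ which is the string of bits of some node, choose recursively a node $s_b$ with these bits. Do this in such a way that $s_{b\conc i}$ is a child of $s_b$ satisfying the conclusion of Claim \ref{claimtwo}. All the nodes $\sigma(s_b)$ lie in the same summand, say the $n$-th, and
\[ |C(s_b)|\leq|C(\sigma(s_b))|\qquad\text{for }b\neq\emptyset. \]
Only nodes of length $1$ have three or more colours, so $\sigma$ preserves the length of every $s_b$. The inequality, used at odd lengths, now gives $z(s_b)\leq z(\sigma(s_b))$ pointwise. At nonzero even lengths, Claim \ref{claimtwo} gives
\begin{equation}\label{eqtau}\tag{$*$}
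\tau\bigl(c(\sigma(s_b))\bigr)=c(s_b),
\end{equation}
where both strings are regarded as colours.

Let $(c,z)\in Y$. The corresponding nodes $s_b$ converge to a branch in the domain of $f$. By continuity, its image under $\sigma$ is the union of the nodes $\sigma(s_b)$. The bits of this image form a pair $(c',z')\in Y_n$ with $z\leq z'$.

Finally, suppose that $P$ projects onto the first factor, and let $m\geq1$. By \eqref{eqtau}, $\tau$ maps a subset of the copy of ${}^m2$ in the $n$-th summand onto ${}^m2$. So it is a bijection between these two finite sets. Thus \eqref{eqtau} determines $c'\restriction m$ from $c\restriction m$.
\end{proof}

A function on a nonempty closed subset of $\Bai$ is continuously bireducible with its composition with a continuous retraction onto that subset. So the functions $g_P$ may be regarded as functions from $\Bai$ to $\Bai$. The Lemma then shows that the theorem of Carroy and Pequignot fails already in $\D_2$.

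\begin{proposition}\label{propD2}
Inclusion on $\mathscr P(\omega)$ embeds into continuous reducibility on $\D_2$.
\end{proposition}

\begin{proof}
Let $g_z=g_P$ for $P=\{(\vec 0,z)\}$. If $g_z\leq g_{z'}$, then $z\leq z'$ by Lemma \ref{lemrigid}. If $z\leq z'$, replace the bits of $z$ by those of $z'$ in every point of the domain. This can only enlarge the sets $C(s)$, and it gives a reduction whose second component undoes the replacement.
\end{proof}

\begin{theorem}\label{thfun}
There is a Borel family $\tp{f_x\mid x\in\Can}$ of functions from $\Bai$ to $\Bai$, all in $\D_3$ and hence of Baire class $2$, such that
\[ x\mathrel{R}y\iff f_x\leq f_y. \]
\end{theorem}

\begin{proof}
Identify $Z$ with a compact subset of $\Can$, and fix $z_*\notin Z$, in such a way that $Z\cup\{z_*\}$ is an antichain for the pointwise order. This can be arranged by writing $01$ for $0$ and $10$ for $1$. Identify also $\Can\times{}^\omega\E$ with $\Can$, as groups under addition modulo $2$, and put
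\[ \code(v,a_1,\dots,a_n)=(v,a_1,\dots,a_n,0,0,\dotsc). \]
Define
\begin{align*}
P_{x,n}&=(\code[\Pa^x_n]\times Z)\cup(\Can\times\{z_*\}),\\
Y_{x,n}&=P_{x,n}\setminus\{(\code(p),z)\mid p\in\Pa^x_n,\ z\in F(p)\}.
\end{align*}
Let $f_x$ be obtained from the sum of two copies of each $g_{P_{x,n}}$, for $n\in\omega$, by one modification: the branches whose bits form a pair outside $Y_{x,n}$ are given a new isolated value $\bot$.

The set $f_x^{-1}(\bot)$ is the intersection of a $G_\delta$ and an $F_\sigma$. So $f_x$ is continuous on each of four $\bDelta^0_3$ sets which partition its domain, and $f_x\in\D_3$. The domains are the sections of a closed subset of $\Can\times(\omega\times2\times{}^{\leq\omega}A)$, which is $K_\sigma$. Hence the canonical retractions turn the $f_x$ into a Borel family of functions from $\Bai$ to $\Bai$.

Let $a$ be a valid edge from $x$ to $y$. For each $n$ there is $\gamma_n\in\Can$ such that $\code(p\conc a)=\code(p)+\gamma_n$ for all $p\in\Pa^x_n$. By Lemma \ref{lempath}, the map $(c,z)\mapsto(c+\gamma_n,z)$ sends $Y_{x,n}$ into $Y_{y,n+1}$, and $P_{x,n}\setminus Y_{x,n}$ into $P_{y,n+1}\setminus Y_{y,n+1}$. Let $\sigma$ send each copy of $D_{P_{x,n}}$ to the corresponding copy of $D_{P_{y,n+1}}$ by adding $\gamma_n$ to the bits in odd positions and to the colours in ${}^{<\omega}2$. Let $\tau$ perform the inverse operation on values and fix $\bot$. Then $f_x=\tau\circ f_y\circ\sigma$.

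Conversely, suppose that $f_x=\tau\circ f_y\circ\sigma$. One of the two copies of $g_{P_{x,0}}$ has a codomain which does not contain $\tau(\bot)$, if the latter is defined at all. On the part of this copy where $f_x\neq\bot$, the function $f_y\circ\sigma$ never takes the value $\bot$. Hence $g_{P_{x,0},Y_{x,0}}$ reduces to a countable sum of functions of the form $g_{P_{y,n},Y_{y,n}}$.

Apply Lemma \ref{lemrigid} to the pairs $(\code(\tp{x}),z)$, for $z\in Z\setminus F(\tp{x})$. We get a single $n$ and a single $c'$ such that for each such $z$ there is $z'\geq z$ with $(c',z')\in Y_{y,n}$. As $Z\cup\{z_*\}$ is an antichain, $z'=z$. So $c'=\code(p)$ for a unique $p\in\Pa^y_n$, and $z\notin F(p)$ for all these $z$. Therefore $F(p)\subseteq F(\tp{x})$, and $x\mathrel{R}y$.
\end{proof}

\section{Sets in spaces of positive dimension}\label{secsets}

Here the tests are tied together by connectedness. We need three classical results.
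\begin{enumerate}[(1)]
\item There is a one-dimensional metrizable continuum $M$ such that every continuous map from a subcontinuum of $M$ into $M$ is constant or the inclusion (Cook \cite{cook}; see also \cite{mackowiak}). Such continua were used to produce antichains in \cite{MSS}.
\item Every compact metrizable space of dimension at most one embeds into $[0,1]^3$ (the Menger--N\"obeling theorem).
\item The domain of a $\D_2$-function between Polish spaces is covered by countably many closed sets on each of which the function is continuous (Jayne and Rogers \cite{JR}).
\end{enumerate}

\begin{theorem}\label{thsets}
Let $X$ be a Polish space containing a copy of $[0,1]^3$. There is a Borel family $\tp{A_x\mid x\in\Can}$ of $G_\delta$ subsets of $X$ such that
\[ x\mathrel{R}y\iff A_x\leq_{\D_2}A_y. \]
If $X$ contains a copy of $[0,1]^4$, the family can be chosen so that these conditions are also equivalent to $A_x\leq_\W A_y$.
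\end{theorem}

\begin{proof}
Choose nondegenerate subcontinua $M_k$ of $M$, for $k\in\omega$, such that every nonempty open subset of $M$ contains one of them. Choose a countable set $N\subseteq M$ whose trace on each $M_k$ is dense in $M_k$. Finally choose embeddings $j_k\colon Z\to M_k\setminus N$ with pairwise disjoint ranges. This can be done recursively, because removing from $M_k$ a countable set and finitely many Cantor sets leaves an uncountable Borel set.

Let $\Pa\cup\{\infty\}$ be the one-point compactification of $\Pa$. The space $(\Pa\cup\{\infty\})\times M$ is one-dimensional, so we may regard it as a subset of $[0,1]^3\subseteq X$. When $X$ contains $[0,1]^4$, we take this cube to be the face $[0,1]^3\times\{0\}$. Put
\begin{align*}
T_x&=(\Pa^x\cup\{\infty\})\times M,\\
A_x&=\Bigl\{(p,m)\in\Pa^x\times M\Bigm| m\notin\bigcup\nolimits_kj_k[F(p)]\Bigr\}.
\end{align*}
Then $T_x$ is compact and $A_x$ is a $G_\delta$ subset of it.

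Let $a$ be a valid edge from $x$ to $y$. Define a continuous map $e\colon T_x\to T_y$ by $e(p,m)=(p\conc a,m)$ and $e(\infty,m)=(\infty,m)$. By Lemma \ref{lempath}, $e^{-1}(A_y)=A_x$. Sending $X\setminus T_x$ to a fixed point outside $A_y$ extends $e$ to a reduction in $\D_2$. If $X$ contains $[0,1]^4$, extend $e$ instead to a continuous $h\colon X\to[0,1]^3$ by Tietze's theorem. Then, for a compatible metric $d$ on $X$,
\[ u\mapsto\bigl(h(u),\min\{1,d(u,T_x)\}\bigr) \]
is a continuous reduction of $A_x$ to $A_y$.

Conversely, let $\theta\in\D_2$ reduce $A_x$ to $A_y$. By the Jayne--Rogers and Baire category theorems, the restriction of $\theta$ to $I=\{\tp{x}\}\times M_k$ is continuous for some $k$. Since $A_x$ is dense in $I$, the connected set $\theta[I]$ lies in $T_y$ and meets $A_y$. So it lies in $\{p\}\times M$ for some $p\in\Pa^y$. Moreover $\theta$ is not constant on $I$, because $I$ meets both $A_x$ and its complement. By the choice of $M$, we have $\theta(\tp{x},m)=(p,m)$ for all $m\in M_k$. Taking $m$ in the range of $j_k$ gives $F(p)=F(\tp{x})$, and hence $x\mathrel{R}y$.
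\end{proof}

\section{Homeomorphism of Polish spaces}\label{sechomeo}

As usual, Polish spaces are coded by the closed subsets of ${}^\omega\RR$ with the Effros Borel structure, and homeomorphism is a $\bSigma^1_2$ relation on this space. Appending an edge to a path is not invertible, so we will now replace paths by finite sets of edges.

\begin{theorem}\label{thhomeo}
Suppose that $R$ is an equivalence relation. There is a Borel map $x\mapsto X_x$ from $\Can$ to the space of Polish spaces such that $x\mathrel{R}y$ if and only if $X_x$ and $X_y$ are homeomorphic.
\end{theorem}

\begin{proof}
Take a locally finite tree whose vertices have pairwise distinct degrees, all at least $3$. Let $D$ be the compact space obtained by adding its ends to its geometric realization, and identify the Cantor set of ends with $Z$.

\begin{claim}\label{claimtree}
Let $F,F'\subseteq Z$. Then $D\setminus F$ is connected, and it is homeomorphic to $D\setminus F'$ only if $F=F'$.
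\end{claim}

\begin{proof}[Proof of the Claim]
The geometric realization is connected and dense in $D\setminus F$. Removing a vertex from $D\setminus F$ leaves as many components as its degree, while removing any other point leaves at most two. So a homeomorphism fixes every vertex. Ends are limits of vertices, so it fixes the points of $Z\setminus F$ as well. Hence $Z\setminus F\subseteq Z\setminus F'$, and we conclude by symmetry.
\renewcommand{\qedsymbol}{$\square$ \textit{Claim}}
\end{proof}

Let $G$ be the compact group of subsets of ${}^{<\omega}2$ under symmetric difference. Identify $\E$ with $\Can$, and let $\iota(a)\in G$ be the set of initial segments of $a$. The map $\iota$ is continuous and its values are infinite and almost disjoint. So distinct finite sets $c$ of edges have distinct sums $\iota(c)=\sum_{a\in c}\iota(a)$.

Say that $c$ \emph{joins} $v$ to $x$ if every point occurs an even number of times in the list formed by $v$, $x$, and the two endpoints of each edge of $c$. Put
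\[ H_{x,\iota(c)}=\{(0,v)\mid c\text{ joins $v$ to }x\}\cup\Bigl(\{1\}\times\Bigl(Q\cup\bigcup\nolimits_{a\in c}K_a\Bigr)\Bigr), \]
and put $H_{x,g}=\emptyset$ if $g\in G$ is not of the form $\iota(c)$. Note that $H_{x,0}=F(\tp{x})$. Let
\[ X_x=\{(g,u)\in G\times D\mid u\notin H_{x,g}\}. \]

The set $H=\{(x,g,z)\mid z\in H_{x,g}\}$ is $K_\sigma$. Indeed, for each $n$ its part with $|c|=n$ is a continuous image of an $F_\sigma$ subset of $\Can\times\E^n\times Z$. Write $H=\bigcup_nH^n$ with each $H^n$ compact and nonempty, and fix a compatible metric $d$ on $\Can\times G\times D$. Then
\[ w\mapsto\bigl(w,\tp{1/d((x,w),H^n)\mid n\in\omega}\bigr) \]
is a closed embedding of $X_x$ into $G\times D\times{}^\omega\RR$, which we regard as a closed subset of ${}^\omega\RR$. On a fixed countable dense subset of $G\times(D\setminus Z)$ this embedding depends continuously on $x$. So $x\mapsto X_x$ is a Borel map into the space of Polish spaces.

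Let $a$ be a valid edge from $x$ to $y$. A set $c$ joins $v$ to $x$ if and only if $c\mathbin{\triangle}\{a\}$ joins $v$ to $y$. Since also $K_a\subseteq Q$, we have $H_{y,g+\iota(a)}=H_{x,g}$ for every $g\in G$. Thus translation by $\iota(a)$ is a homeomorphism of $X_x$ onto $X_y$.

Conversely, the components of $X_x$ are the sets $\{g\}\times(D\setminus H_{x,g})$. If $X_x$ and $X_y$ are homeomorphic, Claim \ref{claimtree} gives $g$ such that $H_{y,g}=F(\tp{x})$. Then $g=\iota(c)$ for a set $c$ of valid edges which joins $x$ to $y$. Each edge of $c$ has either both or neither of its endpoints in the $R$-class of $x$. By parity, $y$ belongs to this class.
\end{proof}

This completes the proof of the Main Theorem.

\begin{remark}
None of the reducibilities in the Main Theorem has an analogue of the Wadge game, that is, a characterization by a game on $\omega$ whose pay-off set is Borel uniformly along Borel families. By Borel determinacy such a game would make the reducibility $\bPi^1_2$ on each Borel family, whereas there are $\bSigma^1_2$ quasi-orders which are not $\bPi^1_2$. For Borel reducibility this follows also from \cite{AK}.
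\end{remark}

Our answer to Question \ref{qmain} leaves some small cases open. The relations of Theorem \ref{thlevels} have uncountable classes, the functions of Theorem \ref{thfun} lie one level above those of Proposition \ref{propD2}, and Theorem \ref{thsets} needs a cube.

\begin{question}
Are the following complete $\bSigma^1_2$ quasi-orders: continuous reducibility between countable Borel equivalence relations, continuous reducibility between Baire class $1$ functions, and Wadge reducibility between Borel subsets of the plane?
\end{question}

\begin{thebibliography}{99}

\bibitem{AK}
S.~Adams and A.~S. Kechris.
Linear algebraic groups and countable Borel equivalence relations.
{\em Journal of the American Mathematical Society}, 13:909--943, 2000.

\bibitem{AM}
A.~Andretta and D.~A. Martin.
Borel-Wadge degrees.
{\em Fundamenta Mathematicae}, 177:175--192, 2003.

\bibitem{CP}
R.~Carroy and Y.~Pequignot.
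A well-quasi-order for continuous functions.
arXiv:2410.13150.

\bibitem{CPV}
R.~Carroy, Y.~Pequignot and Z.~Vidny\'anszky.
Embeddability on functions: order and chaos.
{\em Transactions of the American Mathematical Society}, 371:6711--6738, 2019.

\bibitem{cook}
H.~Cook.
Continua which admit only the identity mapping onto non-degenerate subcontinua.
{\em Fundamenta Mathematicae}, 60:241--249, 1967.

\bibitem{EP}
H.~B. Enderton and H.~Putnam.
A note on the hyperarithmetical hierarchy.
{\em The Journal of Symbolic Logic}, 35:429--430, 1970.

\bibitem{EMS}
F.~van Engelen, A.~W. Miller and J.~Steel.
Rigid Borel sets and better quasi-order theory.
In {\em Logic and Combinatorics}, Contemporary Mathematics 65, pages 199--222. American Mathematical Society, 1987.

\bibitem{FLR}
V.~Ferenczi, A.~Louveau and C.~Rosendal.
The complexity of classifying separable Banach spaces up to isomorphism.
{\em Journal of the London Mathematical Society}, 79:323--345, 2009.

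\bibitem{gao}
S.~Gao.
Some applications of the Adams--Kechris technique.
{\em Proceedings of the American Mathematical Society}, 130:863--874, 2002.

\bibitem{IST}
D.~Ikegami, P.~Schlicht and H.~Tanaka.
Borel subsets of the real line and continuous reducibility.
{\em Fundamenta Mathematicae}, 244:209--241, 2019.

\bibitem{JR}
J.~E. Jayne and C.~A. Rogers.
First level Borel functions and isomorphisms.
{\em Journal de Math\'ematiques Pures et Appliqu\'ees}, 61:177--205, 1982.

\bibitem{kechris}
A.~S. Kechris.
{\em Classical Descriptive Set Theory}.
Graduate Texts in Mathematics 156. Springer-Verlag, 1995.

\bibitem{louveau}
A.~Louveau.
A separation theorem for $\Sigma^1_1$ sets.
{\em Transactions of the American Mathematical Society}, 260:363--378, 1980.

\bibitem{LR}
A.~Louveau and C.~Rosendal.
Complete analytic equivalence relations.
{\em Transactions of the American Mathematical Society}, 357:4839--4866, 2005.

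\bibitem{mackowiak}
T.~Ma\'ckowiak.
Singular arc-like continua.
{\em Dissertationes Mathematicae}, 257, 1986.

\bibitem{MR}
L.~Motto Ros.
Borel-amenable reducibilities for sets of reals.
{\em The Journal of Symbolic Logic}, 74:27--49, 2009.

\bibitem{MSS}
L.~Motto Ros, P.~Schlicht and V.~Selivanov.
Wadge-like reducibilities on arbitrary quasi-Polish spaces.
{\em Mathematical Structures in Computer Science}, 25:1705--1754, 2015.

\bibitem{schlicht}
P.~Schlicht.
Continuous reducibility and dimension of metric spaces.
{\em Archive for Mathematical Logic}, 57:329--359, 2018.

\bibitem{wadge}
W.~W. Wadge.
{\em Reducibility and Determinateness on the Baire Space}.
PhD thesis, University of California, Berkeley, 1983.

\bibitem{zielinski}
J.~Zielinski.
The complexity of the homeomorphism relation between compact metric spaces.
{\em Advances in Mathematics}, 291:635--645, 2016.

\end{thebibliography}
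\end{document}
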